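# Coulomb branches of affine quivers are instanton moduli spaces, and Uhlenbeck spaces are normal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We identify the Coulomb branches of framed quiver gauge theories of untwisted affine type with affine closures of moduli spaces of framed $G$-bundles on surfaces. This was conjectured by Braverman, Finkelberg and Nakajima, and was known in type A. We deduce that the Uhlenbeck space of $G$-instantons on $\mathbb C^2$ is normal for every simple $G$, answering a question of Braverman, Finkelberg and Gaitsgory. We also deduce that its Hilbert series is given by the monopole formula. The symplectic form on the moduli spaces comes from Spaide's splitting $2D+E$ of an anticanonical divisor, applied to a conic bundle.

## 1. Introduction

We work over $\mathbb C$. Let $G$ be simple and simply connected, of rank $\ell\ge2$. (Rank one belongs to the known type A case.) Fix opposite Borel subgroups $B=TN$ and $B_-=TN_-$, and let $\theta$ be the highest root.

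Put $I=\{0,\dots,\ell\}$ and $\hat T=T_{\rm ad}\times\mathbb G_m$. Let $\delta$ be the standard character of the second factor. The affine simple roots $\alpha_0=\delta-\theta,\alpha_1,\dots,\alpha_\ell$ form a basis of the characters of $\hat T$. Put $\alpha_0^\vee=-\theta^\vee\in X_*(T)$ and $c_{ij}=\langle\alpha_i^\vee,\alpha_j\rangle$. Define $m\in\mathbb N^I$ by $m_0=1$ and $\sum m_i\alpha_i^\vee=0$, so that $|m|=\sum m_i=h^\vee$.

For $v,w\in\mathbb N^I$, let $\mathcal M_C(v,w)=\operatorname{Spec}\mathcal A(v,w)$ be the Coulomb branch of the affine Dynkin diagram with dimension vector $v$ and framing $w$. It is defined in [BFN1], and in [NW] when $G$ is not simply laced. We encode $w$ by the cocharacter $\lambda=(\bar\lambda,k)$ of $\hat T$ with $\langle\lambda,\alpha_i\rangle=w_i$.

Let $X=\mathbb P^1_x\times\mathbb P^1_y$ and $D_X=X\setminus\mathbb C^2$. Let $\mathrm{Bun}^d_G$ be the moduli space of $G$-bundles on $X$ of instanton number $d$, framed along $D_X$. Let $\mathcal U_G^d$ be its Uhlenbeck space [BFG], with the reduced structure.

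### Previous results

Mirror symmetry [IS] predicts that $\mathcal M_C(v,w)$ is a moduli space of $G$-instantons. On this basis Cremonesi, Ferlito, Hanany and Mekareeya [CFHM] conjectured a formula for the Hilbert series of $\mathcal U^d_G$.

* Coulomb branches of finite type were determined in [BFN2] and [NW].
* For simply laced affine diagrams with $w=0$, [BFN2] proves an identification under a normality hypothesis known there only in type A. For $w\neq0$, the introduction of [BFN2] conjectures that $\mathcal M_C$ partially compactifies a moduli space of instantons on Taub–NUT space invariant under a cyclic group.
* Nakajima and Takayama [NT] determined the Coulomb branches of affine type A using bow varieties. The obstacle in other types is explained in [Na].
* Later work takes the Coulomb branch as the definition of the Kac–Moody slices [MW], or describes it by blow-ups rather than as a moduli space [Web].
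* Normality of $\mathcal U^d_G$ is left open in the introduction of [BFG]. In type A it follows from [CB]. The ADHM spaces of the other classical groups are studied in [Ch]. No ADHM description is known for exceptional groups.

### New results

In §3 we define a moduli space $M(w)$ of framed parabolic $G$-bundles on a compactification of the orbifold $[\mathbb C^2/\mu_k]$. It is an algebraic model of equivariant Taub–NUT instantons; compare [CH] for unitary groups.

**Theorem A.** The connected components $M(v,w)$ of $M(w)$ are indexed by $v\in\mathbb N^I$. Each is a smooth symplectic variety of dimension $2|v|$. There is a $\hat T$-equivariant open embedding $M(v,w)\subset\mathcal M_C(v,w)$ whose complement has codimension at least two. It is Poisson up to a constant factor.

Let $\Gamma=\mu_k$ act on $X$ by $(\zeta x,\zeta^{-1}y)$. Let $\bar\lambda,\bar\mu\in X_*(T)$ be dominant, with $\langle\bar\lambda,\theta\rangle\le k$ and $\langle\bar\mu,\theta\rangle\le k$. Let $\mathrm{Bun}^d_G(\bar\lambda,\bar\mu)$ be the space of $\Gamma$-equivariant framed bundles on which $\Gamma$ acts through $\bar\mu$ on the framing and through a conjugate of $\bar\lambda$ at the origin. These are the open parts of the double affine Grassmannian slices of [BF].

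**Theorem B.** The nonempty spaces $\mathrm{Bun}^d_G(\bar\lambda,\bar\mu)$, $d\geq 0$, are exactly the spaces $M(v,w)$ with $\sum v_i\alpha_i^\vee=\bar\lambda-\bar\mu$. In particular each is connected, and its ring of functions is $\mathcal A(v,w)$.

**Theorem C.** The variety $\mathcal U^d_G$ is normal, and $\mathcal U_G^d\cong\mathcal M_C(dm,(1,0,\dots,0))$.

**Corollary D.** The variety $\mathcal U^d_G$ has symplectic singularities, so it is Gorenstein with rational singularities. The conjecture of [CFHM] holds: the character of $\mathcal O(\mathcal U^d_G)$ is the monopole formula (2) below.

We do not prove a Kobayashi–Hitchin correspondence for $M(w)$. For $k>1$, we do not prove that the closure of $\mathrm{Bun}^d_G(\bar\lambda,\bar\mu)$ inside $\mathcal U_G^d$ is normal.

### Method

Spaide [Sp] obtains Poisson and symplectic structures on maps framed along $D$ whenever $2D+E$ is anticanonical. He also uses the Lagrangian map $BB\to BG\times BT$, together with the rigidity of framed $T$-bundles on $\mathbb P^1$.

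We work on a conic bundle, where these ideas give the symplectic form, with $D$ a fibre and $E$ two sections carrying Borel reductions. Since $D$ moves, $D+F+E$ is anticanonical for every fibre $F$, including the singular one. The self-duality of the deformation complex then shows that restriction to $F$ is smooth. It follows that two copies of an open zastava space cover $M(v,w)$ up to codimension two. Their gluing realizes geometrically a description of Coulomb branches due to Teleman [Te]. Normality follows from a separate argument that doubles the instanton number.

## 2. Results that we quote

### 2.1. Coulomb branches

See [BFN1, §§2, 5, 6] and, for the extension to symmetrizers, [NW].

Orient the Dynkin diagram. An index $a$ is a pair $(i,r)$ with $1\le r\le v_i$, and $i(a)=i$ is its *colour*. Put $\mathfrak h=\operatorname{Spec}\mathbb C[z_a]$ and $\mathfrak S=\prod S_{v_i}$. Then $\mathbb A^v=\mathfrak h/\mathfrak S$ is the space of monic polynomials $Q_i(z)=\prod_{i(a)=i}(z-z_a)$. In $K=\mathbb C(\mathfrak h)[u_a^{\pm1}]$ put
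$$\eta_a=u_a\,\frac{\prod_{i\to j}Q_j(z_a)^{|c_{ji}|}}{Q_i'(z_a)},\qquad i=i(a).\tag{1}$$

**(C1)** The algebra $\mathcal A=\mathcal A(v,w)$ is a finitely generated normal subalgebra of $K^{\mathfrak S}$, free over $\mathbb C[\mathbb A^v]$. For a prime divisor $H\subset\mathfrak h$ with local ring $\mathcal O_H$, put $\mathcal A_H=\mathcal A\otimes_{\mathbb C[\mathbb A^v]}\mathcal O_H\subset K$. Then $\mathcal A=K^{\mathfrak S}\cap\bigcap_H\mathcal A_H$. One has $\mathcal A_H=\mathcal O_H[u^{\pm1}]$ except in the following cases, where $i=i(a)$ and $j=i(b)$.

* If $H=\{z_a=0\}$, then $\mathcal A_H$ is spanned over $\mathcal O_H$ by the monomials $z_a^{\max(-w_in_a,0)}u^n$.
* If $H=\{z_a=z_b\}$ and $i\to j$, it is spanned by the $(z_a-z_b)^{\max(|c_{ji}|n_a-|c_{ij}|n_b,\,0)}u^n$.
* If $H=\{z_a=z_b\}$ and $i=j$, it is $\mathcal O_H[u^{\pm1},(u_a-u_b)/(z_a-z_b)]$.

Up to a constant, the Poisson bracket is that of
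$$\omega_C=\sum_a\frac{2}{(\alpha_{i(a)},\alpha_{i(a)})}\,dz_a\wedge d\log u_a .$$

**(C2)** The algebra $\mathcal A$ is filtered by the dominant coweights $n$ of $\prod GL_{v_i}$, with $\operatorname{gr}\mathcal A=\bigoplus_n\mathbb C[\mathfrak h]^{\mathfrak S_n}[n]$. Here $\mathfrak S_n$ is the stabilizer of $n$. One has $f[n]\cdot f'[n']=ff'[n+n']$, provided none of the linear forms $n_a$ and $|c_{ji}|n_a-|c_{ij}|n_b$ takes strictly opposite signs on $n$ and $n'$.

**(C3)** The algebra and its filtration are graded by the weights of $\hat T$, with $u_a$ of weight $\alpha_{i(a)}$. They are also graded by $\deg z_a=2$ and $\deg\eta_a=2+w_i-\sum_jv_jc_{ji}$, where $i=i(a)$. When the graded pieces are finite dimensional, the character is
$$\sum_n q^{2\Delta(n)}\,e^{\sum_a n_a\alpha_{i(a)}}\,\operatorname{Hilb}_q\big(\mathbb C[\mathfrak h]^{\mathfrak S_n}\big),\tag{2}$$
$$2\Delta(n)=\sum_aw_{i(a)}|n_a|+\sum_{i(a)\ne i(b)}|c_{i(b)i(a)}n_a-c_{i(a)i(b)}n_b|-2\sum_{i(a)=i(b)}|n_a-n_b|.$$
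The last two sums run over unordered pairs.

### 2.2. Affine flags and zastava spaces

Let $\mathcal I$ be the smooth group scheme on $\mathbb P^1_t$ of $G$-valued functions that lie in $B$ at $0$ and in $N_-$ at $\infty$. Let $\mathfrak Y$ be the stack of $\mathcal I$-torsors. It is the quotient of Kashiwara's flag scheme by the negative pro-unipotent group; see [Ka] and [BFG]. The torus $\hat T$ acts on it.

**(F1)** The stack $\mathfrak Y$ is smooth and connected. Its points are indexed by the affine Weyl group, and codimension equals length. The trivial torsor is an open point without automorphisms. Its complement is the union of the Schubert divisors $\Theta_i$, $i\in I$, and any three of them meet in codimension at least three. The divisor $\Theta_0$ is the locus where the underlying $G$-bundle is nontrivial. For $J\subsetneq I$, the complement of $\bigcup_{j\notin J}\Theta_j$ is the flag variety of finite type $J$ modulo its negative unipotent group.

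**(F2)** Let $\varepsilon$ be the unique trivialization over the open point, and let $\vartheta_i$ be local equations of the $\Theta_i$. Then $\varepsilon\prod_i\vartheta_i^{\alpha_i^\vee}$ is a regular section of the $T$-torsor at $t=0$. Indeed, this can be checked in codimension one, where it is the Gauss decomposition in $SL_2$.

Let $Z^v$ be the space of maps $\mathbb A^1_z\to\mathfrak Y$ that are trivial outside a finite set and meet $\Theta_i$ in a divisor $\{Q_i=0\}$ of degree $v_i$. In families, "finite" means finite over the base. We obtain $\pi:Z^v\to\mathbb A^v$. Gluing along $\varepsilon$ gives *factorization*: over pairs of disjoint configurations, $Z^{v'+v''}$ pulls back to $Z^{v'}\times Z^{v''}$.

If $v$ is a single point of colour $i$, the maps are $\exp\big(\eta_af_i/(z-z_a)\big)$ with $\eta_a\neq0$, where $f_i$ is the Chevalley generator. By factorization, $(z_a,\eta_a)$ are coordinates on any $Z^v$, modulo $\mathfrak S$, over the locus of distinct points.

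**(F3)** Suppose $v$ involves at most two colours. Since $\ell\ge2$, $Z^v$ is then an open zastava space of finite type, and $\pi$ is flat. If $|v|\le2$, then $Z^v=\mathcal M_C(v,0)$, with coordinates related by (1). See [BFN2, §§2–3] and [NW, §3 and Theorem 4.1].

**(F4)** Let $k\geq1$, and let $\nu$ be a dominant coweight of $T_{\rm ad}$ with $\langle\nu,\theta\rangle\le k$. Put $e_\beta(\nu)=\langle\nu,\beta\rangle$ for a root $\beta>0$, and $e_\beta(\nu)=k+\langle\nu,\beta\rangle$ for $\beta<0$. Thus $0\le e_\beta(\nu)\le k$. The centralizer $L_\nu$ of $\nu(\Gamma)$ in $G$ is connected. The roots with $e_\beta(\nu)=0$ define a Borel subgroup $B_\nu=TN_\nu$ of $L_\nu$.

Let $t=x^k$. Conjugation by $x^\nu$ identifies a parahoric subgroup with the group of $\Gamma$-equivariant $G$-valued functions of $x$. The functions of $t$ lying in $B$ (resp. $N$) at $t=0$ correspond to those lying in $B_\nu$ (resp. $N_\nu$) at $x=0$.

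Hence, also in families, a bundle with a $B$-reduction at $t=0$ is the same as an equivariant bundle of isotropy type $\nu$ with a $B_\nu$-reduction of its $L_\nu$-torsor at $x=0$ [BS]. The same holds for $N$ and for the opposite subgroups. Stacks of parahoric $G$-torsors on $\mathbb P^1$ are smooth and connected [He].

### 2.3. Uhlenbeck spaces

See [BFG, §§3–7].

**(U1)** The variety $\mathrm{Bun}_G^d$ is smooth of dimension $2dh^\vee$. It is also the moduli space of framed bundles on $\mathbb P^2$, so $G_{\rm ad}\times(GL_2\ltimes\mathbb C^2)$ acts on it. It is dense and open in the irreducible affine variety $\mathcal U^d_G$, with complement of codimension $2h^\vee-2$ for $d>0$. Dilations contract $\mathcal U^d_G$ to a point.

**(U2)** The jumping lines $x=\text{const}$ define a map $\mathrm{Bun}^d_G\to\operatorname{Sym}^d\mathbb A^1$. Away from these lines a framed bundle is canonically trivial. Gluing along this trivialization gives factorization over pairs of disjoint divisors.

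**(U3)** An embedding $G\subset SL_n$ of Dynkin index $\iota$ induces a morphism $\mathcal U_G^d\to\mathcal U_{SL_n}^{\iota d}$. The target is the ADHM variety, which is normal by [CB].

## 3. Framed bundles on a conic bundle

### The surface

Let $k\ge1$. Let $\tilde X$ be the blow-up of $X$ at $p_0=(0,\infty)$ and $p_\infty=(\infty,0)$. The group $\Gamma$ fixes both exceptional curves pointwise. Let $Y$ be the quotient of $\tilde X$ by $\Gamma$, taken as a stack near $(0,0)$ and $(\infty,\infty)$ and as a variety elsewhere. It is smooth and proper.

The function $z=xy$ defines $\rho:Y\to\mathbb P^1$. The exceptional curves give sections $\Sigma_0$ and $\Sigma_\infty$. Put
$$\Sigma=\Sigma_0+\Sigma_\infty,\qquad D=\rho^{-1}(\infty),\qquad F=\rho^{-1}(0)=F_x\cup F_y .$$
Here $F_x=\{x=0\}$ meets $\Sigma_0$, and $F_y=\{y=0\}$ meets $\Sigma_\infty$.

Put $t=x^k$ and $s=y^{-k}=t/z^k$. Over $z\ne0,\infty$ the surface is $\mathbb G_m\times\mathbb P^1_t$. Away from $D$, we have coordinates $(z,s)$ along $\Sigma_0$ and $(z,t^{-1})$ along $\Sigma_\infty$.

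If $k=0$, that is, if $w=0$, take $Y=\mathbb P^1_z\times\mathbb P^1_t$ and $s=t$. In all cases the form $\Omega=dz\wedge dt/t$ shows that
$$-K_Y=2D+\Sigma.\tag{3}$$

### The moduli space

Define a smooth affine group scheme $\mathcal J$ on $Y$ by gluing.

* Away from $F_x$, its sections are the $G$-valued functions $g$ that lie in $B$ along $\Sigma_0$ and in $N_-$ along $\Sigma_\infty$. For $k=0$ this is the whole definition.
* Near $F_x\setminus\Sigma_0$, we require instead that $\operatorname{Ad}(x^{\bar\lambda})g$ be regular.
* Near $F_x\cap\Sigma_0$, we require that $\operatorname{Ad}(z^{\bar\lambda})g$ be regular and lie in $B$ along $\Sigma_0$.

All $\mathcal J$-torsors are required to be trivial at the orbifold points. Let $M(w)$ be the stack of $\mathcal J$-torsors on $Y$ trivialized along $D$.

If $\bar\lambda\in X_*(T)$, a $\mathcal J$-torsor is a $G$-bundle with isotropy $\bar\lambda|_\Gamma$ at the origin, a $B$-reduction on $\Sigma_0$ and an $N_-$-reduction on $\Sigma_\infty$. A trivialization of the torsor is then a frame $\mathsf e$ off $F_x$ such that $\mathsf ex^{-\bar\lambda}$ and $\mathsf ez^{-\bar\lambda}$ are regular in the two charts above.

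On each fibre over $z\ne0$, including $D$, the cohomology of $\operatorname{Lie}\mathcal J$ is computed by the acyclic complex $\mathfrak g\to\mathfrak g/\mathfrak b\oplus\mathfrak g/\mathfrak n_-$. The automorphism group of the trivial torsor there is $B\cap N_-=1$. So triviality on such a fibre is an open condition, and the trivialization $\varepsilon$ is unique.

Consequently $M(w)$ is also the stack of torsors on $Y\setminus D$ that are trivial on all but finitely many fibres. In particular $M(0)=\bigsqcup_vZ^v$.

### Duality

For $P\in M(w)$, consider the subsheaves $E_{nn}\subset E_{bn},E_{nb}\subset E_{bb}$ of its adjoint bundle. The first letter says whether sections lie in $\mathfrak b$ or in $\mathfrak n$ along $\Sigma_0$. The second says whether they lie in $\mathfrak b_-$ or in $\mathfrak n_-$ along $\Sigma_\infty$. Thus $E_{bn}$ is the twist of $\operatorname{Lie}\mathcal J$ by $P$.

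**Lemma 1.**

1. $M(w)$ is a smooth separated algebraic space, with tangent space $H^1(Y,E_{bn}(-D))$ at $P$.
2. The four sheaves $E_{**}(-D)$ have the same cohomology, and $\omega(\xi,\xi')=\int_Y(\xi\cup\xi')\,\Omega$ is a nondegenerate 2-form on $M(w)$.
3. For every fibre $F'\neq D$, the restriction map $M(w)\to\mathrm{Bun}_{\mathcal J}(F')$ is smooth. For $k\geq1$, so is $M(w)\to\mathrm{Bun}_{\mathcal J}(F_x)\times\mathrm{Bun}_{\mathcal J}(F_y)$.

*Proof.* Since $\mathfrak b^\perp=\mathfrak n$, the invariant form gives $E_{bn}^\vee=E_{nb}(\Sigma)$ and $E_{nn}^\vee=E_{bb}(\Sigma)$. The sheaf $E_{nb}$ has no sections on a general fibre. By (3), the linear equivalence $F'\sim D$, and Serre duality,
$$H^2(E_{bn}(-D))=H^0(E_{nb}(-D))^*=0,\qquad H^2(E_{bn}(-D-F'))=H^0(E_{nb})^*=0 .$$

The first vanishing gives smoothness. Uniqueness of $\varepsilon$ shows that there are no automorphisms.

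For separatedness, consider two families over a discrete valuation ring. An isomorphism over the generic point matches their trivializations $\varepsilon$, so it is regular at the generic point of the special fibre. It is a section of an affine scheme of isomorphisms, regular in codimension one, so it extends. This proves (1).

The successive quotients of the sheaves $E_{**}(-D)$ are $\mathfrak t\otimes\mathcal O_{\mathbb P^1}(-1)$, which is acyclic. The pairing $\omega$ is skew when computed on $H^1(E_{nn}(-D))$. It is perfect because it equals the Serre pairing of this space with $H^1(E_{bb}(-D))$. This proves (2).

The second vanishing shows that $H^1(Y,E_{bn}(-D))\to H^1(F',E_{bn})$ is onto. The map from $H^1(F,E_{bn})$ to $H^1(F_x,E_{bn})\oplus H^1(F_y,E_{bn})$ is also onto, since $F_x\cap F_y$ has dimension zero. All the stacks involved are smooth, so (3) follows. ∎

## 4. The case $w=0$

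This section follows the codimension-one method of [BFN2]. Let $\mathbb A^\bullet\subset\mathbb A^v$ be the open set where at most one equality $z_a=z_b$ holds.

**Proposition 2.** The space $Z^v$ is irreducible of dimension $2|v|$, and (1) identifies $\mathcal O(Z^v)$ with $\mathcal A(v,0)$. Over $\mathbb A^\bullet$, the map $Z^v\to\mathcal M_C(v,0)$ is an isomorphism.

*Proof.* By Lemma 1(3), the evaluation map $Z^v\times\mathbb A^1\to\mathfrak Y$ is smooth. By (F1), the locus in $Z^v$ where three different $Q_i$ have a common root therefore has codimension at least two. Away from this locus, $\pi$ is flat, by factorization and (F3).

It follows that $\pi^{-1}(\mathbb A^v\setminus\mathbb A^\bullet)$ has codimension at least two, and that the locus of distinct points is dense. The coordinates $(z_a,\eta_a)$ show that this locus is irreducible of dimension $2|v|$.

Over $\mathbb A^\bullet$, the space $Z^v$ is étale locally a product of spaces $Z^{v'}$ with $|v'|\le2$. So $\pi$ is affine and flat there, and $\pi_*\mathcal O$ is determined by its localizations in codimension one.

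Along $H=\{z_a=z_b\}$, compare the variables $u_c$ defined by (1) with those defined by (1) on the individual factors. Their ratios are units of $\mathcal O_H$. If $a$ and $b$ have the same colour, the ratios for $a$ and for $b$ agree on $H$. Such substitutions preserve the rings listed in (C1). By (F3), $\pi_*\mathcal O$ and $\mathcal A(v,0)$ therefore define the same sheaf of algebras on $\mathbb A^\bullet$.

Finally, take global sections, using that $\mathcal A(v,0)$ is free and $Z^v$ is smooth. ∎

## 5. Two zastava charts

In this section $k\ge1$. Let $\mathfrak B\to\mathbb A^1$ be the smooth stack of $\mathcal J$-torsors on the fibres of $\rho$.

**Lemma 3.** There are open immersions $j^\pm:\mathfrak Y\times\mathbb A^1\to\mathfrak B$ over $\mathbb A^1$ with the following properties.

* Over $z\ne0$ they are isomorphisms, and $(j^-)^{-1}j^+$ is the action of $\lambda(z)\in\hat T$.
* Over $z=0$, the image of $j^+$ consists of the torsors trivial on $F_x$, and the image of $j^-$ consists of those trivial on $F_y$.

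*Proof.* *Construction.* The map $\gamma=(z,t):Y\setminus D\to\mathbb A^1\times\mathbb P^1$ contracts $F_x$, and $\gamma^*\{t=0\}=\Sigma_0+kF_x$. Write $e_\beta=e_\beta(\bar\lambda)$.

Near $t=0$, a section of $\mathcal I$ is a product of a $T$-valued function and root elements, where the coefficients of the negative roots are divisible by $t$. Since every $e_\beta\ge0$, it pulls back to a section of $\mathcal J$. We obtain a homomorphism $\gamma^*\mathcal I\to\mathcal J$ that is an isomorphism off $F_x$. Pullback followed by extension of structure group defines $j^+$.

*The map $j^+$ is étale.* The $\mathfrak t$-summands of $\operatorname{Lie}\mathcal J$ and $\gamma^*\operatorname{Lie}\mathcal I$ agree. The $\beta$-summand of the former is that of the latter twisted by $\mathcal O(e_\beta F_x)$.

The curve $F_x$ has one orbifold point $o$, of order $k$, and $\mathcal O(F_x)|_{F_x}=\mathcal O(-o)$. For $1\le e\le k$, the sheaf $\mathcal O(-e\,o)$ pushes forward to $\mathcal O_{\mathbb P^1}(-1)$ on the coarse curve, so it is acyclic. Since $R\gamma_*\mathcal O=\mathcal O$ and $e_\beta\le k$, we get
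$$R\gamma_*\operatorname{Lie}\mathcal J=\operatorname{Lie}\mathcal I .$$
This identity persists on each fibre over $\mathbb A^1$, by flatness. It also persists after twisting by an $\mathcal I$-torsor, because it is local on the target. So $j^+$ is an isomorphism on tangent complexes.

*The fibre over zero.* Let $R=H^0(F_x,\mathcal J)$. By the preceding computation, evaluation at $o$ maps $\operatorname{Lie}R$ isomorphically onto $\operatorname{Lie}B_{\bar\lambda}$. In particular $T$ is a maximal torus of $R$.

An element of $R$ normalizing $T$ takes values in $N_G(T)$, and lies in $B$ at one point. It is therefore $T$-valued, hence constant. So $R$ is connected, and evaluation at $o$ gives $R\cong B_{\bar\lambda}$.

A torsor on $F$ that is trivial on $F_x$ is thus the same as a torsor on $F_y$ with a $B_{\bar\lambda}$-reduction at $o$. By (F4), this is the same as an $\mathcal I$-torsor on $\mathbb P^1_t$, and the resulting equivalence is $j^+$. Hence $j^+$ is étale, injective on points, and bijective on automorphism groups. It is an open immersion with the stated image.

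*The second chart.* For $j^-$, use the map $(z,s)$, which contracts $F_y$, and replace $g$ by $\operatorname{Ad}(z^{\bar\lambda})g$. The $\beta$-summand is now twisted by $e_{-\beta}F_y$, and the $\mathfrak t$-summand by $kF_y$. The group $H^0(F_y,\mathcal J)$ is the unipotent radical of the Borel subgroup opposite to $B_{\bar\lambda}$. The proof is otherwise the same.

Finally, the change from $(t,g)$ to $(s,\operatorname{Ad}(z^{\bar\lambda})g)$ multiplies the root vector of $\beta+n\delta$ by $z^{\langle\bar\lambda,\beta\rangle+nk}$. This is the action of $\lambda(z)$. ∎

Let $U^+$ and $U^-$ be the open subsets of $M(w)$ where $P$ is trivial on $F_x$ and on $F_y$ respectively. By Lemma 3, each is isomorphic to $\bigsqcup_vZ^v$.

**Proposition 4.** Each connected component of $M(w)$ meets $U^+$ in a single $Z^v$. Call this component $M(v,w)$. Then $\mathcal O(M(v,w))=\mathcal A(v,w)$.

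*Proof.* The stacks $\mathrm{Bun}_{\mathcal J}(F_x)$ and $\mathrm{Bun}_{\mathcal J}(F_y)$ are smooth and connected by (F4); the second is a $T$-torsor over a parahoric stack. In both, the trivial torsor is open, because $H^1(\operatorname{Lie}\mathcal J)=0$ on each curve by the proof of Lemma 3. Hence it is dense.

Lemma 1(3) now shows that $U^+$ and $U^-$ are dense, and that
$$\operatorname{codim}\big(M(w)\setminus(U^+\cup U^-)\big)\ge2.\tag{4}$$
Since $M(w)$ is smooth, the first assertion follows from Proposition 2.

The element $\lambda(z)$ multiplies $f_i$ by $z^{-w_i}$. So where the $z_a$ are distinct and nonzero, the coordinates of the two charts are related by
$$z_a^-=z_a,\qquad\eta_a^-=z_a^{-w_{i(a)}}\eta_a,\qquad u_a^-=z_a^{-w_{i(a)}}u_a .$$
By (4) and Proposition 2, $\mathcal O(M(v,w))$ is the intersection in $K^{\mathfrak S}$ of two copies of $\mathcal A(v,0)$, one in the variables $u$ and one in the variables $u^-$.

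We compute this intersection by (C1). If $H$ is not a coordinate hyperplane, both local rings equal $\mathcal A(v,w)_H$. If $H=\{z_a=0\}$ and $i=i(a)$, their intersection is
$$\bigoplus_n\mathcal O_Hu^n\ \cap\ \bigoplus_n\mathcal O_Hz_a^{-w_in_a}u^n=\bigoplus_n\mathcal O_Hz_a^{\max(-w_in_a,0)}u^n .$$
This is again $\mathcal A(v,w)_H$. ∎

## 6. Proof of Theorem A

For $k=0$ put $U^\pm=M(0)$. In all cases we now have a $\hat T$-equivariant birational morphism $M=M(v,w)\to\mathcal M_C(v,w)$. We will use the following fact.

$(*)$ *The section $\varepsilon\prod_iQ_i(z)^{\alpha_i^\vee}$ trivializes the $T$-torsor of the universal $\mathcal J$-torsor on $M\times(\Sigma_0\setminus D)$.*

Indeed, by (F2) it has no zeros or poles over $U^-$. So each component of its divisor is a union of lines $\{P\}\times\mathbb A^1$. But the section is regular at the generic point of every such line.

**Proposition 5.** The map $M\to\mathcal M_C(v,w)$ is an open embedding, with complement of codimension at least two.

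*Proof.* We first show that regular functions separate points.

The restriction of $P$ to a finite order neighbourhood of $\Sigma_\infty\setminus D$ is a torsor on $\mathbb A^1$ under a unipotent group $V$. The same holds along $\Sigma_0\setminus D$, once we use $(*)$ to trivialize the $T$-part.

Such a torsor is trivial. Comparing a trivialization with $\varepsilon$ (or with the section in $(*)$) gives an element of $V((z^{-1}))$, well defined modulo $V[z]$. It has a unique representative in $V[[z^{-1}]]$ equal to $1$ at infinity. This construction works in families, so the Taylor coefficients of the representative are regular functions on $M$.

Suppose $P$ and $P'$ have the same $Q_i$ and the same Taylor coefficients. The isomorphism $\varepsilon\mapsto\varepsilon'$ is defined off finitely many fibres, and it now extends to the formal neighbourhood of $\Sigma$. It is therefore regular at the points of $\Sigma$. Every component of every fibre meets $\Sigma$. So the isomorphism is regular in codimension one, hence everywhere, and $P\cong P'$.

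The morphism is thus separated, injective and birational, and its target is normal. By Zariski's main theorem it is an open embedding. If the complement contained a prime divisor, the affine target would have a rational function with poles only along that divisor. This would contradict $\mathcal O(M)=\mathcal A(v,w)$. ∎

**Proposition 6.** The form $\omega$ is a nonzero constant multiple of $\omega_C$. In particular it is closed.

*Proof.* We work in $U^+$, where the $z_a$ are distinct and nonzero.

*Vertical directions.* Let $\xi$ be a tangent vector. Fact $(*)$ identifies the $T$-torsors on $\Sigma_0$ along the deformation. This identification respects the framing at infinity, because the $Q_i$ are monic. It therefore gives the lift of $\xi$ to $H^1(E_{nn}(-D))$.

On a fibre where $P$ is trivial, $H^1(E_{nn})=\mathfrak t$ measures the change in the relative position $\prod Q_i^{\alpha_i^\vee}$ of the two unipotent reductions. So, up to a fixed sign, $\xi$ restricts on that fibre to
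$$\varphi_\xi(z)=\sum_a\frac{dz_a(\xi)}{z-z_a}\,\alpha^\vee_{i(a)} .$$

Now cut the base along a small circle around $z_a$, and reglue $P$ by a constant $\tau\in T$ in the frame $\varepsilon$. Rescale the $N_-$-reduction inside the circle accordingly. This multiplies $u_a$ by $\alpha_i(\tau)^{\pm1}$, where $i=i(a)$, and fixes the other coordinates.

For $h\in\mathfrak t$, the corresponding tangent vector is $\pm\alpha_i(h)\,u_a\partial_{u_a}$. It is represented by the Čech cocycle $h$ in $H^1(\mathbb P^1,\rho_*E_{bb}(-\infty))$. Up to a fixed constant, its pairing with $\xi$ is
$$\operatorname{Res}_{z=z_a}(h,\varphi_\xi)\,dz=(h,\alpha_i^\vee)\,dz_a(\xi)=\frac{2\alpha_i(h)}{(\alpha_i,\alpha_i)}\,dz_a(\xi).$$
So for a suitable constant $\kappa\neq0$, the form $\psi=\omega-\kappa\omega_C$ is annihilated by every $u_a\partial_{u_a}$.

*Invariance.* Regluing preserves $\omega$. To see this, note that the root summands of $E_{nn}$ are acyclic over an annulus around the circle. Each tangent vector therefore has a Dolbeault representative that is $\mathfrak t$-valued over a smaller annulus.

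This representative is also a cocycle for the reglued bundle. It represents the transported tangent vector, because a class in $H^1(E_{bn}(-D))$ is determined by its restrictions near the nontrivial fibres. The integral defining $\omega$ is unchanged.

Regluing also preserves $\omega_C$. Hence $\psi=\pi^*\psi_0$ for a rational 2-form $\psi_0$ on $\mathbb A^v$.

*Conclusion.* By (C1) and Proposition 2, the equations $u_a=1$ define a section of $\pi$ over $\mathbb A^\bullet$. The form $\omega_C$ vanishes on it, so $\psi_0$ is the pullback of $\omega$ along this section. Thus $\psi_0$ is regular on $\mathbb A^\bullet$, and hence on $\mathbb A^v$.

Under scaling of $z$ with $t$ fixed, both $\omega$ and $\omega_C$ have weight one. A nonzero homogeneous regular 2-form on $\mathfrak h$ has weight at least two. So $\psi_0=0$. ∎

Propositions 2, 4, 5 and 6 prove Theorem A.

## 7. Proof of Theorem B

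Let $P\in M(v,w)$, viewed as a parabolic $G$-bundle. Pull it back to $\mathbb C^2\subset\tilde X$. Tildes denote the reduced preimages of curves in $\tilde X$. Extend the pullback to an equivariant bundle $\tilde P$ on $\tilde X$ by declaring the following frames regular:
$$\mathsf e\,y^{\bar\mu}\ \text{ near }\tilde\Sigma_0\setminus\tilde D,\qquad \mathsf e\,x^{-\bar\mu}\ \text{ near }\tilde\Sigma_\infty\setminus\tilde D,\qquad\varepsilon\,x^{-\bar\mu}\ \text{ near }\tilde D .$$
Here $\mathsf e$ is any local frame of $P$ compatible with its reductions. These prescriptions are consistent by (F4) and the identity $y^{\bar\mu}=x^{-\bar\mu}z^{\bar\mu}$. We obtain:

* an equivariant bundle $\tilde P$ with isotropy $\bar\lambda$ at the origin;
* a framing along $\tilde D$ on which $\Gamma$ acts through $\bar\mu$;
* a reduction of the $L_{\bar\mu}$-bundle on $\tilde\Sigma_0$ to $B_{\bar\mu}$, and a reduction of the one on $\tilde\Sigma_\infty$ to the opposite unipotent subgroup, both compatible with the framing.

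This is an equivalence between $M(w)$ and the stack of such data. Away from $\tilde D$, the inverse is given by (F4). Near $\tilde D$, a bundle trivial on $\tilde D$ is trivial on the nearby fibres, since $H^1(\tilde D,\mathcal O)=0$. It is therefore pulled back from an $L_{\bar\mu}$-bundle on the base. The two reductions are transversal there and single out a frame, which recovers $\varepsilon x^{-\bar\mu}$.

By $(*)$, the $T$-bundle on $\tilde\Sigma_0$ is trivialized over $\mathbb A^1$ by
$$\varepsilon\prod_iQ_i^{\alpha_i^\vee}z^{-\bar\lambda}y^{\bar\mu}=\varepsilon x^{-\bar\mu}\cdot z^{\bar\mu-\bar\lambda}\prod_iQ_i^{\alpha_i^\vee}.\tag{5}$$
So it has degree zero exactly when $\sum v_i\alpha_i^\vee=\bar\lambda-\bar\mu$.

A $B_{\bar\mu}$-bundle of degree zero on $\mathbb P^1$, framed at one point, is uniquely trivial, also in families. The same holds for bundles under a unipotent group. So in degree zero, $\tilde P$ is trivial on both exceptional curves and descends to a framed bundle on $X$. Conversely, the pullback of a framed bundle on $X$ has unique reductions of this kind, namely the constant ones. Therefore
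$$\bigsqcup_d\mathrm{Bun}_G^d(\bar\lambda,\bar\mu)\ \cong\bigsqcup_{\sum v_i\alpha_i^\vee=\bar\lambda-\bar\mu}M(v,w).$$

The vectors $v$ on the right differ by multiples of $m$, so these components have distinct dimensions. Each term on the left has pure dimension $-\chi(X,\operatorname{ad}(-D_X))^\Gamma$. By equivariant Riemann–Roch, this number depends only on $d$, $\bar\lambda$ and $\bar\mu$. Hence each nonempty term is a single $M(v,w)$. ∎

Take $k=1$ and $\bar\lambda=\bar\mu=0$. Comparing dimensions gives
$$A_d:=\mathcal O(\mathrm{Bun}^d_G)=\mathcal A\big(dm,(1,0,\dots,0)\big).\tag{6}$$
In this case $P$ is simply the pullback of the instanton bundle to $Y=\tilde X$. The torus $\hat T$ acts as the product of $T_{\rm ad}$ and the diagonal torus of $SL_2$.

## 8. Normality

By (U1), $A_d$ is the normalization of $\mathcal O(\mathcal U^d_G)$. Dilations grade it nonnegatively, with degree zero part $\mathbb C$. Let $\mathcal M_d=\operatorname{Spec}A_d$, and let $\mathfrak m$ be the ideal of its vertex.

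Fix an embedding $G\subset SL_n$ of index $\iota$. Let
$$f_d:\mathcal M_d\to\operatorname{Spec}\mathcal O(\mathrm{Bun}^{\iota d}_{SL_n})=\mathcal U_{SL_n}^{\iota d}$$
be the induced map, and let $R_d\subset A_d$ be the image of $f_d^*$. By (U3),
$$R_d\subset\mathcal O(\mathcal U^d_G)\subset A_d .$$
We will prove that $R_d=A_d$.

Let $K_d$ be the kernel of the differential of $f_d$ at the vertex. It is a module over $G_{\rm ad}\times SL_2$, dual to $\mathfrak m/(\mathfrak m^2+R_d\cap\mathfrak m)$. By graded Nakayama, it suffices to show that $K_d=0$.

**Lemma 7.** The coefficients of all the $Q_i$ lie in $R_d$.

*Proof.* On the dense open set $U^+$, the polynomial $Q_0$ defines the pullback of the divisor of nontrivial bundles in $\mathrm{Bun}_G(\mathbb P^1)$. This divisor is irreducible, and it is the set-theoretic preimage of the corresponding divisor for $SL_n$. So the polynomial $Q_0$ for $SL_n$ restricts to a positive power of $Q_0$. The coefficients of a monic polynomial are polynomials in the coefficients of any fixed positive power of it. This proves the claim for $i=0$.

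For $z$ near $\infty$, a framed bundle is trivial on the conic $xy=z$, which passes through $p_0$ and $p_\infty$. Comparing the framings at these two points along the conic gives $g(z)\in G(A_d[[z^{-1}]])$ with $g(\infty)=1$. The same construction applies to $SL_n$, so $g(z)\in G(R_d[[z^{-1}]])$.

Write $g=n_-hn$ for the Gauss decomposition. Then $\varepsilon h$ is the constant section of the $T$-bundle on $\Sigma_0$ given by the framing at $p_0$. By (5), $h=\prod_iQ_i^{\alpha_i^\vee}$. Applying the $i$-th fundamental weight, for $i\neq0$, gives $Q_i/Q_0^{m_i}\in R_d[[z^{-1}]]$. ∎

**Lemma 8.** For every $d$, the module $K_d$ has no nonzero $\hat T$-invariants.

*Proof.* We use the generation argument of [BFN1, §6] and [Wee]. Write a dominant coweight as $n=n^++n^-$, where $n^+=\max(n,0)$ and $n^-=\min(n,0)$ coordinatewise. Both summands are dominant. None of the linear forms in (C2) has opposite signs on them.

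The ring $\mathbb C[\mathfrak h]^{\mathfrak S_n}$ is generated by the invariants of $\mathfrak S_{n^+}$ and of $\mathfrak S_{n^-}$, as one sees using power sums. By (C2), $\operatorname{gr}A_d$ is therefore generated by the summands with $n\ge0$ or $n\le0$. Apart from $n=0$, these summands have nonzero $\hat T$-weight.

So $A_d$ is generated by the coefficients of the $Q_i$ and by elements of nonzero weight. Hence those coefficients span $(\mathfrak m/\mathfrak m^2)^{\hat T}$. Now apply Lemma 7. ∎

*Proof of Theorem C.* Suppose $K_d\ne0$. We will construct a nonzero $\hat T$-invariant in $K_{2d}$, contradicting Lemma 8.

Every nonzero representation of $G_{\rm ad}$ has a zero weight. So there is a nonzero $T$-invariant vector in $K_d$. Translate it by $(1,0)\in\mathbb C^2$. We obtain a nonzero $T$-invariant tangent vector $\xi$, killed by $df_d$, at a point $p\in\mathcal M_d$ with jumping divisor $d\cdot[1]$.

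Let $\sigma=-1\in SL_2$. The point $\sigma p$ has jumping divisor $d\cdot[-1]$, which is disjoint from that of $p$.

The space of pairs of disjoint divisors of degree $d$ is affine, and it is étale over $\operatorname{Sym}^{2d}\mathbb A^1$. Global functions commute with flat base change. So (U2) gives an étale map
$$\phi:(\mathcal M_d\times\mathcal M_d)_{\rm disj}\to\mathcal M_{2d}.$$
Since $\phi$ comes from gluing bundles, it is symmetric in its two arguments and equivariant under $G$ and $\sigma$. It also satisfies $f_{2d}\circ\phi=\phi_{SL_n}\circ(f_d\times f_d)$.

It follows that
$$\zeta=d\phi(\xi,\sigma\xi)$$
is a nonzero tangent vector at $p'=\phi(p,\sigma p)$, and that $df_{2d}(\zeta)=0$. By symmetry and equivariance, both $p'$ and $\zeta$ are fixed by $T\times\langle\sigma\rangle$.

Let $\mathcal E$ be the module of relative Kähler differentials of $f_{2d}$. The vector $\zeta$ is a nonzero $T\times\langle\sigma\rangle$-invariant functional on the fibre of $\mathcal E$ at $p'$.

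Choose a graded $G_{\rm ad}\times SL_2$-stable subspace $W\subset\mathcal E$ that maps isomorphically onto $\mathcal E/\mathfrak m\mathcal E=K_{2d}^*$. By graded Nakayama, $W$ generates $\mathcal E$, so it surjects onto the fibre at $p'$. Hence $W^{T\times\langle\sigma\rangle}\ne0$.

This space is an $SL_2$-module on which $-1$ acts trivially, so it has a zero weight. Therefore $K_{2d}^{\hat T}\ne0$, which is the desired contradiction.

So $R_d=\mathcal O(\mathcal U_G^d)=A_d$. Together with (6), this proves the theorem. ∎

The proof also shows that, for any faithful representation of $G$, the ADHM invariants of the associated vector bundle generate $\mathcal O(\mathrm{Bun}^d_G)$.

*Proof of Corollary D.* The variety $\mathcal U_G^d$ is normal, and the complement of its symplectic open subset $\mathrm{Bun}_G^d$ has codimension $2h^\vee-2\ge4$. The symplectic form therefore extends to a symplectic form on the smooth locus. By Flenner's theorem [Fl], it extends to a regular form on any resolution. So the singularities are symplectic, and hence rational Gorenstein [Be].

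It remains to compare gradings. Under dilations, $z$ has degree $2$ and $t=x$ has degree $1$. The generator $f_0$ is $t^{-1}$ times a root vector, and the other $f_i$ do not involve $t$. The expression $\exp(\eta_af_i/(z-z_a))$ then shows that $\eta_a$ has degree $3$ in colour $0$ and degree $2$ in the other colours. This is the grading in (C3), because $\sum_jm_jc_{ji}=0$. So the character of $\mathcal O(\mathcal U_G^d)$ is (2). ∎
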